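\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
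\numberwithin{equation}{section}

\begin{document}

\title{Small minimal log discrepancies in bounded multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on klt type singularities of bounded dimension and multiplicity, every minimal log discrepancy in $[0,1]$ of a pair of bounded index is computed by a divisor of bounded Mather log discrepancy. In this range, and in every dimension, we deduce the ACC for mld's and the Musta\c{t}\u{a}--Nakamura conjecture, uniformly over all klt singularities of bounded multiplicity and index. We also deduce Shokurov's index conjecture in this range when the index one cover has bounded multiplicity.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two conjectures of Shokurov organize the study of the minimal log discrepancy, or mld. The ACC conjecture says that mld's in a fixed dimension satisfy the ascending chain condition when the boundary coefficients satisfy the descending chain condition. Together with lower semicontinuity, recently announced by Landi~\cite{Lan26}, it implies the termination of flips~\cite{Sho04}. The index conjecture says that the dimension and the mld of a klt singularity bound its Cartier index. The klt hypothesis cannot be dropped~\cite{NS26}.

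Ambro proved both conjectures for toric singularities~\cite{Amb06,Amb09}. Moraga treated quotient singularities with mld in a small interval $(0,\epsilon_n)$~\cite{Mor20}, and Nakamura and Shibata treated all quotient singularities~\cite{NS22a,NS22b}. In dimension three, the index conjecture holds for canonical singularities~\cite{Kaw15}, and the ACC holds for terminal pairs~\cite{HLL22}, on smooth varieties~\cite{Kaw23}, and on bounded families~\cite{CL26}. In higher dimensions the literature says much less once the equations or the boundary are arbitrary. Musta\c{t}\u{a} and Nakamura reduced the ACC on a fixed germ to a conjectural bound for a divisor computing the mld, and proved this bound for surfaces and for monomial ideals~\cite{MN18}.

This article treats the interval $[0,1]$ in every dimension, for singularities of bounded multiplicity. We make no assumption on their equations or on their local volumes.

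\begin{introthm}\label{thm:acc}
Fix positive integers $n,e,I$ and a set $\Lambda\subset\rr_{>0}$ with the descending chain condition. Consider the log canonical germs $x\in(X,B)$ such that
\begin{enumerate}
\item $X$ is klt of dimension $n$, $IK_X$ is Cartier, and $\mult_xX\leq e$, and
\item $B=\sum b_jB_j$, where $b_j\in\Lambda$ and each $B_j$ is an effective Cartier divisor.
\end{enumerate}
The values of $\mld_x(X,B)$ which lie in $[0,1]$ satisfy the ascending chain condition.
\end{introthm}

\begin{introthm}\label{thm:index}
Fix positive integers $n,e$ and a rational number $a\in(0,1]$. Let $x\in(X,B)$ be an $n$-dimensional klt germ with standard coefficients and $\mld_x(X,B)=a$. Assume that its index one cover has multiplicity at most $e$. Then the Cartier index of $K_X+B$ at $x$ is bounded in terms of $n$, $e$, and the denominator of $a$.
\end{introthm}

For rational singularities of a given dimension, bounding the multiplicity is the same as bounding the embedding dimension~\cite{HW15}. The singularities above need not be complete intersections. They do not form a bounded family, and their local volumes can be arbitrarily small, as the $A_r$ surface singularities show. The case $a=1$ of Theorem~\ref{thm:index} covers canonical singularities with a crepant divisor over the closed point.

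Both theorems follow from a bound on a divisor computing the mld. We write $\widehat a_E(X)$ for the Mather log discrepancy of $E$~\cite{dFEI08}, recalled in Section~\ref{subsec:forms}.

\begin{introthm}\label{thm:mather}
Given positive integers $n,e,I$, there is a number $C(n,e,I)$ with the following property. Let $x\in X$ be an $n$-dimensional germ of klt type with $\mult_xX\leq e$. Let $(X,B)$ be a log canonical pair such that $I(K_X+B)$ is Cartier and $\mld_x(X,B)\leq1$. Then some divisor $E$ computing $\mld_x(X,B)$ satisfies $\widehat a_E(X)\leq C(n,e,I)$.
\end{introthm}

The divisor has to be chosen. Over $xy=z^r$, all exceptional curves of the minimal resolution compute the mld, and the $j$-th one has Mather log discrepancy $1+\min\{j,r-j\}$.

When $K_X$ is $\qq$-Cartier we have $a_E(X,0)\leq\widehat a_E(X)$. We thus obtain the conjecture of Musta\c{t}\u{a} and Nakamura on $[0,1]$, with a bound that does not depend on the germ.

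\begin{introcor}\label{cor:mn}
In the setting of Theorem~\ref{thm:acc}, assume that $\Lambda$ is finite and $\mld_x(X,B)\leq 1$. Then $\mld_x(X,B)$ is computed by a divisor $E$ for which $a_E(X,0)$ is bounded in terms of $n,e,I$, and $\Lambda$.
\end{introcor}

These results fall short of the full conjectures. We use the bounds on the multiplicity and on the mld in an essential way, and Theorem~\ref{thm:acc} also assumes a bound on the index. In particular, they do not contain the toric and quotient cases above.

We outline the proof of Theorem~\ref{thm:mather}. Among the divisors computing the mld, we pick one along which the coordinates of a finite projection vary as early as possible. Suppose that, in a sequence of examples, some coordinates vary only at unbounded order. We regard the other coordinates as constants, rescale, and pass to a limit. This gives a variety over a field $\kappa((t))$ with a pluricanonical form, whose divisorial valuations lift back to the sequence. A first minimal model program, run on the members of the sequence, produces a non-archimedean disc in the limit. Convexity on this disc controls a second minimal model program, run on the limit. Its outcome contains a surface singularity, over which we find either a log discrepancy below the mld or a better choice of divisor.

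Limits of sequences of singularities were introduced by de Fernex and Musta\c{t}\u{a}~\cite{dFM09} and by Koll\'ar~\cite{Kol08}, and were applied to mld's in~\cite{Kaw14,MN18}. Those limits keep the jets of bounded order. Ours is taken after an unbounded rescaling, so it detects the terms of high order. The pigeonhole argument in the proof of Theorem~\ref{thm:index} follows the toric case~\cite{Bor97,Amb09}, and the deduction of Theorem~\ref{thm:acc} from Corollary~\ref{cor:mn} follows~\cite{MN18}.

\section{Preliminaries}

This section collects what we need about forms, finite projections, valued fields, and minimal models. Varieties are defined over $\cc$, and $x$ is a closed point. We use the terminology of~\cite{Kol13}, and $a_E(X,B)$ denotes the log discrepancy. A germ is of \emph{klt type} if it is klt for some boundary. Such a germ has rational singularities, so it is Cohen--Macaulay.

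\subsection{Forms and log discrepancies}\label{subsec:forms}

Let $F$ be a function field of dimension $n$ over $\cc$. A valuation of $F$ is \emph{divisorial} if it equals $c\ord_E$, with $c\in\qq_{>0}$ and $E$ a prime divisor on a model of $F$. A nontrivial restriction of a divisorial valuation to a subfield is divisorial. For a nonzero rational $I$-canonical form $\phi$, we put
\[
A_\phi(c\ord_E)=c\left(1+\ord_E(\phi)/I\right).
\]
For a tuple $z$, we write $dz$ and $\dlog z$ for the wedge products of the $dz_j$ and of the $dz_j/z_j$. We abbreviate $\phi\wedge\psi^{\otimes I}$ to $\phi\wedge\psi$.

\begin{lemma}\label{lem:forms}
Let $v$ be a divisorial valuation of $F$.
\begin{enumerate}
\item We have $A_{f\phi}(v)=A_\phi(v)+v(f)/I$. The number $A_\phi(v)$ is unchanged if we extend $v$ to a finite extension of $F$.
\item We have $A_{\dlog z}(v)\geq0$ for every transcendence basis $z$. If $z_1,\dots,z_{n-1}$ are units and $v(z_n)\neq0$, then equality holds if and only if the residues of $z_1,\dots,z_{n-1}$ are algebraically independent.
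\item If $w$ is a divisorial valuation of $F(t)$ extending $v$, then $A_{\phi\wedge\dlog t}(w)\geq A_\phi(v)$. Equality holds for the Gauss extension with $w(t)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) follows from the Hurwitz formula. For (2), the form $\dlog z$ has at most a simple pole along $E$. In the stated case, its residue is a nonzero multiple of $\dlog\bar z_1\wedge\dots\wedge\dlog\bar z_{n-1}$. For (3), write $\phi=f(\dlog z)^{\otimes I}$ with $A_{\dlog z}(v)=0$, and apply (1) and (2) to $w$.
\end{proof}

By (1), we may use $A_\phi$ on algebraic extensions of $F$. If $I(K_X+B)$ is Cartier, then near $x$ there is an $I$-canonical form $\omega$ with $\dv(\omega)=-IB$, and $a_E(X,B)=A_\omega(\ord_E)$. The \emph{Mather log discrepancy} of a divisorial valuation $v$ centered at $x$ is
\[
\widehat a(v)=\min\{A_{df_1\wedge\dots\wedge df_n}(v)\mid f_1,\dots,f_n\in\mm_x\},
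\]
and $\widehat a_E(X)=\widehat a(\ord_E)$. We fix generators of $\mm_x$ and call their linear combinations \emph{linear forms}. General linear forms attain the minimum above.

\subsection{Finite projections}

Let $x\in X$ be of klt type, of dimension $n$ and multiplicity at most $e$. Let $y=(y_1,\dots,y_n)$ be linear forms generating a reduction of $\mm_x$. Then $R=\widehat{\OO}_{X,x}$ is a normal domain, free of rank at most $e$ over $\cc[[y]]$. By Izumi's inequality, divisorial valuations centered at $x$ extend to valuations of $R$.

\begin{lemma}\label{lem:projection}
Let $v$ be a divisorial valuation centered at $x$. Let $g$ be a general linear form, and let $Q\in\cc[[y]][T]$ be its characteristic polynomial. Then $Q$ is irreducible, and its derivative $Q_T$ satisfies
\[
v(Q_T(y,g))\leq eA_{dy}(v)\quad\text{and}\quad Q_T(y,g)R\subset\cc[[y]][g].
\]
\end{lemma}

\begin{proof}
Let $(r_l)$ be a basis of $R$ over $\cc[[y]]$, and let $(r_l^*)$ be the dual basis for the trace. Each $r_l^*dy$ is a section of the canonical module of $R$. Since $X$ has rational singularities, such sections are regular on a resolution. Hence $v(r_l^*)\geq-A_{dy}(v)$.

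Extend $v$ to an algebraic closure of $\Frac R$. Let $\sigma$ be an embedding of $\Frac R$ in it over $\cc[[y]]$, other than the inclusion. Duality gives $\sum_l(r_l-\sigma r_l)r_l^*=1$. Thus $v(r_l-\sigma r_l)\leq A_{dy}(v)$ for some $l$. The linear forms generate $R$ over $\cc[[y]]$, and their conjugates are integral. Hence $v(g-\sigma g)\leq A_{dy}(v)$ for general $g$. So $g$ is a primitive element, and multiplying over all $\sigma$ gives the bound. The inclusion is Euler's lemma on the conductor.
\end{proof}

\begin{lemma}\label{lem:points}
Let $H\supset\cc$ be a complete discretely valued field. Let $y'_1,\dots,y'_n\in H$ be algebraically independent elements of positive order which induce a divisorial valuation on $\cc(y')$. If $g'\in H$ is a root of $Q(y',T)$, then $(y,g)\mapsto(y',g')$ extends to an embedding of $\Frac R$ in $H$. It induces a divisorial valuation of $\cc(X)$ centered at $x$.
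\end{lemma}

\begin{proof}
By Izumi's inequality, $\cc[[y]]\to H$ is injective. So is its extension to the domain $\cc[[y]][g]$, which is integral over $\cc[[y]]$ and has fraction field $\Frac R$. Finally, $R$ is local and integral over $\cc[[y]]$, and $\cc(X)$ is finite over $\cc(y)$.
\end{proof}

\subsection{Valued fields}

All residue fields have characteristic zero. So a finite extension of valued fields with the same value group is unramified. Its valued embeddings in a henselian extension of the base correspond to the embeddings of the residue fields.

We use two results from model theory. The first is the Ax--Kochen--Ershov theorem~\cite{vdD14}. The second is the elimination of field quantifiers~\cite{Bas91,Fle11}.

\begin{theorem}\label{thm:ake}
Consider henselian valued fields with algebraically closed residue field of characteristic zero.
\begin{enumerate}
\item An inclusion of two such fields with the same value group is elementary.
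\item Let $H$ be such a field, and let $Z\subset H$ be definable with parameters in a subfield $F$. There are polynomials $p_1,\dots,p_r\in F[Y]$ such that, if $Y\in Z$ and $p_l(Y')\in p_l(Y)(1+\mm_H)$ for all $l$, then $Y'\in Z$.
\end{enumerate}
\end{theorem}

\begin{definition}
Let $F$ be a valued field containing an element $t$ with $\ord t=1$. An element of its value group is \emph{finite} if it lies between two integers. Dividing by the finite elements gives the \emph{coarse valuation} of $F$. We denote its residue field by $F^\flat$, and the residue of $f$ by $f^\flat$. The valuation $\ord$ descends to $F^\flat$. If $F$ is henselian, then so are the coarse valuation and $F^\flat$.
\end{definition}

\subsection{Minimal models}

We work over excellent local $\qq$-algebras with dualizing complexes. Resolutions exist by~\cite{Tem08}. Bertini's theorem and the results of~\cite{BCHM10} hold by~\cite{LM22}. We need the following case.

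\begin{theorem}\label{thm:mmp}
Let $W$ be regular and projective over such a ring, and let $\Gamma$ be a rational boundary with simple normal crossings. Assume that $\Gamma$ is $\qq$-linearly equivalent to a relatively big klt boundary, and that $K_W+\Gamma\sim_\qq G\geq0$. Then a $(K_W+\Gamma)$-MMP ends with a $\qq$-factorial dlt pair on which the transform of $G$ is semiample. It contracts only components of $G$, and it preserves the sections of divisible multiples of $G$.
\end{theorem}

\begin{lemma}\label{lem:germ}
Let $(W,\Gamma)$ be $\qq$-factorial and dlt. Let $F$ and $E$ be components of $\Gamma$ with coefficients $1$ and $b\in(0,1)$, and consider a generic point of $E\cap F$. This point has codimension two, and $F$ is the only component of $\lfloor\Gamma\rfloor$ through it. The completed strict henselization of $W$ at this point has a cyclic cover $\Spec\kappa'[[\xi,\zeta]]$, \'etale in codimension one, on which $F$ is $\xi=0$. If $E$ is $\varepsilon=0$ on the cover, then $b\ord_\zeta\varepsilon(0,\zeta)\leq1$.
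\end{lemma}

\begin{proof}
The codimension is two by $\qq$-factoriality. The point lies on $E$, so it is not a log canonical center. Thus the pair is plt there, and the description follows from~\cite[Section 3.3]{Kol13}. The inequality is adjunction to $\xi=0$.
\end{proof}

\section{Bounding the Mather log discrepancy}

This section contains the proof of Theorem~\ref{thm:mather}. Let $x\in(X,B)$ be as in that theorem, with $X$ affine. Until the last proof of the section, we assume that
\[
a:=\mld_x(X,B)<1.
\]
Fix an $I$-canonical form $\omega$ with $\dv(\omega)=-IB$, and linear forms $y_1,\dots,y_n$ generating a reduction of $\mm_x$. For a divisorial valuation $w$ of $\cc(X)(t)$, put $A(w)=A_{\omega\wedge\dlog t}(w)$. Lemma~\ref{lem:forms}(3) gives
\begin{equation}\label{eq:lower}
A(w)\geq a\quad\text{if $w|_{\cc(X)}$ is integer valued and centered at $x$.}
\end{equation}

\subsection{Minimal sections}

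We call $w$ a \emph{minimal section} if it is integer valued, $w(t)=1$, its restriction to $\cc(X)$ is centered at $x$, and $A(w)=a$. By Lemma~\ref{lem:forms}(3), minimal sections exist, and each one restricts to a multiple of a divisor computing the mld.

Let $w$ be a minimal section, and let $H$ be the strict henselization of $\cc(X)(t)$ at $w$. Let $H_j$ be the algebraic closure of $\cc(t,y_1,\dots,y_j)$ in $H$. It is henselian with value group $\zz$, and its residue field $\kappa_j$ is algebraically closed of transcendence degree $j$ over $\cc$. Put
\[
\lambda_j=\max\{w(y_j-c)\mid c\in H_{j-1}\}\geq1.
\]
The maximum exists because $\kappa_j\neq\kappa_{j-1}$. If $c$ attains it, then the residue of $\tau_j=(y_j-c)/t^{\lambda_j}$ does not lie in $\kappa_{j-1}$. We have
\begin{equation}\label{eq:flag}
dy_1\wedge\dots\wedge dy_j\wedge\dlog t=t^{\lambda_1+\dots+\lambda_j}\,d\tau_1\wedge\dots\wedge d\tau_j\wedge\dlog t.
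\end{equation}
Hence $v=w|_{\cc(X)}$ satisfies
\begin{equation}\label{eq:mather}
\widehat a(v)\leq A_{dy}(v)\leq\lambda_1+\dots+\lambda_n.
\end{equation}

We choose the minimal section and the ordering of the $y_j$ so that $(\lambda_1,\dots,\lambda_n)$ is \emph{lexicographically smallest}. Then, for $l\geq j$, there is $c\in H_{j-1}$ with $w(y_l-c)\geq\lambda_j$. In particular, $\lambda_1\leq\dots\leq\lambda_n$.

\begin{proposition}\label{prop:main}
The number $\lambda_n$ is bounded in terms of $n$, $e$, and $I$.
\end{proposition}

Suppose that the proposition fails. Take a sequence of examples, indexed by $i$, with $\lambda_n\to\infty$, and fix a nonprincipal ultrafilter. We suppress the index $i$. Statements about the members of the sequence are meant for almost all $i$, and constants $C,C_1,C_2,\dots$ are independent of $i$. Since $Ia\in\zz$, we may assume that $a$ is constant.

Let $k\geq0$ be the number of indices $j$ with $\lambda_j/\lambda_n\to0$. Put
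\[
d=n-k\geq1,\qquad N=\lambda_{k+1},\qquad\alpha=\lambda_1+\dots+\lambda_k,\qquad K=H_k.
\]
Then $N\to\infty$, $\alpha/N\to0$, and $\lambda_n\leq CN$. Let $\OO_K$ be the valuation ring of $K$. For $1\leq l\leq d$, choose $c_l\in t\OO_K$ such that $u_l=y_{k+l}-c_l$ has order at least $N$. The function
\[
q_1=u_1/t^N
\]
has order zero, and its residue does not lie in $\kappa_k$.

Take $g$ and $Q$ from Lemma~\ref{lem:projection}. The function $(dy)^{\otimes I}/\omega$ is regular at $x$, so it equals $S(y,g)/Q_T(y,g)$ for some $S\in\cc[[y]][T]$ of degree less than $e$. Its order is at most $IA_{dy}(v)$. By~\eqref{eq:mather}, the orders $m_1$ of $Q_T(y,g)$ and $m_2$ of $S(y,g)$ are at most $m$, where $m$ is a constant positive integer multiple of $N$. Put $\omega_0=\dlog\tau_1\wedge\dots\wedge\dlog\tau_k\wedge\dlog t$. By~\eqref{eq:flag}, we have $\omega\wedge\dlog t=\varpi\wedge\omega_0$, where
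\[
\varpi=\pm\frac{Q_T}{S}\,(t^\alpha\tau_1\cdots\tau_k\,du)^{\otimes I}
\]
is a form relative to $K$.

Regard $Q$ and $S$ as elements of $\widehat{\OO}_K[[u]][T]$, and truncate them modulo $(t^N,u)^{10m/N}$. We obtain polynomials $\widetilde Q,\widetilde S\in\OO_K[u,T]$ of bounded degree, with $\widetilde Q$ monic in $T$. Define $\widetilde\varpi$ by the formula for $\varpi$, using $\widetilde Q$ and $\widetilde S$. By Hensel's lemma, $\widetilde Q(u,T)$ has a root $\tilde g\in H$ with $\ord(\tilde g-g)\geq9m$.

\begin{lemma}\label{lem:test}
Let $H'$ be a henselian valued extension of $K$ with value group $\frac1h\zz$. Let $(u',g')$ be a zero of $\widetilde Q$ in $H'$ with
\[
\ord u'_l\geq N/2,\qquad\ord\widetilde Q_T(u',g')\leq2m,\qquad\ord\widetilde S(u',g')\leq2m.
\]
Assume that $H'$ is algebraic over $K(u')$ and has units $z_1,\dots,z_d$ whose residues are algebraically independent over $\kappa_k$. Then the valuation of $\cc(t,y)$ induced by $u\mapsto u'$ extends to a divisorial valuation $w'$ of $\cc(X)(t)$, with values in $\frac1h\zz$ and center $x$ on $X$, such that
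\[
IA(w')=\ord\left(\widetilde\varpi(u',g')/(dz)^{\otimes I}\right).
\]
\end{lemma}

\begin{proof}
At $(u',g')$, the truncation errors have order at least $5m$. By Hensel's lemma, $Q(u',T)$ has a root in the completion of $H'$ which agrees with $g'$ to order at least $3m$. At this root, $Q_T$ and $S$ have the same orders as $\widetilde Q_T(u',g')$ and $\widetilde S(u',g')$. Lemma~\ref{lem:points} gives $w'$, and $A_{dz\wedge\omega_0}(w')=0$ by Lemma~\ref{lem:forms}(2).
\end{proof}

\subsection{The limit field}

Let $\KK\subset\HH$ be the ultraproducts of the fields $K\subset H$, and let $\kappa$ be the residue field of $\KK$. The field $\KK^\flat$ is complete by saturation. Thus $\KK^\flat=\kappa((t))$, with valuation ring $\OO=\kappa[[t]]$. Put
\[
\LL=\KK(u,\tilde g)\subset\HH,\qquad L=\LL^\flat.
\]
The field $\LL$ is finite over $\KK(u)$. Its elements are represented by rational functions of bounded degree. Our first task is to show that these suffice to describe $w$.

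\begin{lemma}\label{lem:trdeg}
The residue field of $\KK(u)$ has transcendence degree $d$ over $\kappa$.
\end{lemma}

\begin{proof}
Let $Z_d\subset H^d$ be the set of $U$ such that all $\ord U_l\geq N$ and $\widetilde Q(U,T)$ has a root at which $\widetilde Q_T$ and $\widetilde S$ have orders $m_1$ and $m_2$. For $j=d,\dots,1$, let $Z_{j-1}\subset H^{j-1}$ be the set of $U$ for which there is $c\in H$ with the following property: every integral element of $H$ is a sum of two integral elements $\tau$ satisfying $(U,c+t^{\lambda_{k+j}}\tau)\in Z_j$. These sets are defined by formulas independent of $i$, with parameters in $K$. They have two properties.

(a) \emph{We have $(u_1,\dots,u_j)\in Z_j$.} This holds for $j=d$. Assume it for $j$, and write $u_j=c+t^{\lambda_{k+j}}\tau_{k+j}$ with $c\in H_{k+j-1}$. Let $\tau\in H$ be integral with residue outside $\kappa_{k+j-1}$. The strict henselization of $H_{k+j-1}(\tau)$ is isomorphic to $H_{k+j}$ over $H_{k+j-1}$, by $\tau\mapsto\tau_{k+j}$. By Theorem~\ref{thm:ake}(1), we get $(u_1,\dots,u_{j-1},c+t^{\lambda_{k+j}}\tau)\in Z_j$. Every integral element is a sum of two such $\tau$. This proves the claim for $j-1$.

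(b) \emph{Let $U\in Z_{j-1}$, and let $F$ be the algebraic closure of $K(U)$ in $H$. Then $(U,c+t^{\lambda_{k+j}}\tau)\in Z_j$ for some $c\in F$ and some integral $\tau$ with residue outside the residue field of $F$.} Indeed, the element $c$ in the definition can be taken in $F$, by Theorem~\ref{thm:ake}(1). Apply the definition to an element whose residue is outside the residue field of $F$. One of its two summands has the same property.

Now suppose that the residue field of $\KK(u_1,\dots,u_j)$ is algebraic over that of $\KK(u_1,\dots,u_{j-1})$. Let $\FF$ be the algebraic closure of the latter field in $\HH$. Then $\FF(u_j)$ and $\FF$ have the same residue field and value group. Hence the set $\{\ord(u_j-c)\mid c\in\FF\}$ has no maximum. It is bounded by $\lambda_{k+j}$, so its elements are at most $\lambda_{k+j}-1$.

Every $\rho$ algebraic over $\FF$ satisfies $\ord(u_j-\rho)<\ord(u_j-c)$ for some $c\in\FF$. Otherwise $\ord(\rho-c)\geq\ord(u_j-c)$ for all $c\in\FF$. Since $\FF$ is henselian, the same inequality holds for the conjugates of $\rho$, and so for their average. This average lies in $\FF$ and would give a maximum.

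Apply this to the roots of the polynomials which Theorem~\ref{thm:ake}(2) attaches to the fiber of $Z_j$ over $(u_1,\dots,u_{j-1})$. By (a), this fiber contains a ball
\[
\{Y\mid\ord(Y-c)\geq\lambda_{k+j}-1\},\qquad c\in\FF.
\]
By \L o\'s's theorem, the same holds for almost all $i$, with $c\in H_{k+j-1}$. Replace $u_j$ with $c+t^{\lambda_{k+j}-1}\tau_{k+j}$, and use (b) repeatedly to reach a point of $Z_d$. Lemma~\ref{lem:test} gives an integer valued $w'$. The orders $m_1$ and $m_2$ are unchanged, while the exponent of $t$ in~\eqref{eq:flag} for $j=n$ has dropped by one. So $A(w')=a-1$, contrary to~\eqref{eq:lower}.
\end{proof}

Choose $z_1,\dots,z_d\in\KK[u]$ of order zero whose residues are algebraically independent over $\kappa$. Then $L$ is a finite extension of $\KK(z)^\flat=\KK^\flat(z^\flat)$. So $L$ is a function field of dimension $d$ over $\kappa((t))$.

A \emph{vertical valuation} of $L$ is an integer valued valuation $\nu$, nonnegative on $\OO$, with $\nu(t)>0$, whose residue field has transcendence degree $d$ over $\kappa$.

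\begin{lemma}\label{lem:lift}
Let $\nu$ be a vertical valuation and $h=\nu(t)$. Let $\ord'$ be the composite of the coarse valuation of $\LL$ with $\nu/h$. Let $z'_1,\dots,z'_d\in\LL$ be units for $\ord'$ whose residues are algebraically independent over $\kappa$. Then Lemma~\ref{lem:test} applies for almost all $i$, and gives valuations $w'$ with
\[
IA(w')=\ord'\left(\widetilde\varpi/(dz')^{\otimes I}\right).
\]
For these valuations, the residues of $z'_1,\dots,z'_d$ are algebraically independent over $\kappa_k$.
\end{lemma}

\begin{proof}
Let $H'$ be the strict henselization of $K(t^{1/h})(Y_1,\dots,Y_d)$ for the Gauss valuation, and let $\HH'$ be the ultraproduct. The strict henselization of $(L,\nu/h)$ is contained in that of $\KK^\flat(t^{1/h})(z'^\flat)$. So $L$ embeds in $\HH'^\flat$ as a valued field, with $z'^\flat\mapsto Y^\flat$. The extension $\LL/\KK(z')$ is unramified for the coarse valuation. Hence the embedding lifts to an embedding of $(\LL,\ord')$ in $\HH'$ over $\KK$, with $z'\mapsto Y$.

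Let $(u',g')$ be the image of $(u,\tilde g)$. The valuations $\ord$ and $\ord'$ differ by a finite amount on each nonzero element of $\LL$. Thus the inequalities of Lemma~\ref{lem:test} hold at $(u',g')$. The algebraic relations between $u'$ and $Y$, and the Jacobian $du'/dY$, are given by expressions of bounded degree. We conclude by \L o\'s's theorem.
\end{proof}

Apply the lemma to $\nu=\ord$ and $z'=z$. By~\eqref{eq:lower}, the function $f=\widetilde\varpi/(dz)^{\otimes I}$ has order at least $Ia$. On the other hand,
\[
a=A(w)=\ord(f)/I+A_{\dlog z\wedge\omega_0}(w).
\]
By Lemma~\ref{lem:forms}(2), we obtain $\ord f=Ia$, and
\begin{equation}\label{eq:indep}
\text{the residues of $z_1,\dots,z_d$ at $w$ are algebraically independent over $\kappa_k$}
\end{equation}
for almost all $i$. We define a nonzero $I$-canonical form on $L$ over $\kappa((t))$ by
\[
\varpi^\flat=f^\flat(dz^\flat)^{\otimes I}.
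\]
For $z'$ as in Lemma~\ref{lem:lift}, the derivations $\partial/\partial z'_j$ preserve the coarse valuation ring of the unramified extension $\LL/\KK(z')$ and its maximal ideal. So $(dz/dz')^\flat=dz^\flat/dz'^\flat$. We put
\[
A^\flat(\nu)=\frac1I\,\nu\left(\varpi^\flat/(dz'^\flat)^{\otimes I}\right).
\]
The valuations of Lemma~\ref{lem:lift} then satisfy $A(hw')=A^\flat(\nu)$.

\begin{proposition}\label{prop:limit}
Let $\nu$ be a vertical valuation of $L$.
\begin{enumerate}
\item We have $A^\flat(\nu)\geq a$.
\item It is impossible that $\nu(t)=1$, $A^\flat(\nu)=a$, $\nu(q_1^\flat)<0$, and the residue of $q_1^\flat t^{-\nu(q_1^\flat)}$ is transcendental over $\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), apply~\eqref{eq:lower} to $hw'$. In the situation of (2), take $z'_1=q_1t^{-\nu(q_1^\flat)}$. Then $w'$ is a minimal section, and its sequence begins with $\lambda_1,\dots,\lambda_k,N+\nu(q_1^\flat)$. This contradicts the choice of $w$.
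\end{proof}

We also need generators of $L$ which come from functions on $X$ with controlled denominators.

\begin{lemma}\label{lem:generators}
There are polynomials $q_1,\dots,q_r\in\KK[u,T]$, with $q_1$ as above and including $z_1,\dots,z_d$, such that
\begin{enumerate}
\item each $q_l(u,g)$ has order zero, and the $q_l(u,g)^\flat$ generate $L$ over $\kappa((t))$, and
\item $t^{C_1N}q_l$ has integral coefficients, for a constant integer $C_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p\in\OO_K[u]$ have a unit coefficient. We claim that
\begin{equation}\label{eq:polynomial}
\ord p(u)\leq\deg(p)\,(\lambda_{k+1}+\dots+\lambda_n).
\end{equation}
Indeed, $(\partial p/\partial u_l)\,du=\pm dp\wedge\bigwedge_{j\neq l}du_j$. By Lemma~\ref{lem:forms}(2) and~\eqref{eq:flag}, a partial derivative lowers the order by at most $\lambda_{k+1}+\dots+\lambda_n$. Some iterated derivative of $p$ is a unit at $u$, and the claim follows.

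Extend $\ord$ to an algebraic closure of $\HH$. Call an element $\rho$ \emph{close} if $\ord(\rho-\tilde g)-m$ is positive and not finite. The element $g$ is close. The other roots of $\widetilde Q(u,T)$ are not, because $\ord\widetilde Q_T(u,\tilde g)\leq m$. Among the close elements which are algebraic over $\KK(u)$, choose $\rho_0$ of least degree. Krasner's lemma, for the coarse henselization of $\KK(u)$, gives $L\subset\KK(u,\rho_0)^\flat$.

So each nonzero element of $L$ equals $p(\rho_0)^\flat$, where $p\in\KK(u)[T]$ has smaller degree than $\rho_0$. No root of $p$ is close. Factoring $p$, we find that $p(\rho_0)^\flat=p(\tilde g)^\flat=p(g)^\flat$. Now clear denominators, and multiply by elements of $\KK$ to get order zero. We obtain polynomials $q_l\in\KK[u,T]$ without close roots in $T$ which satisfy (1).

If $\rho$ is not close, then $\ord(g-\rho)\leq\min\{0,\ord\rho\}+2m$. By Gauss's lemma, the coefficients of the powers of $T$ in $q_l(u,T)$ have order at least $-2em$. Statement (2) now follows from~\eqref{eq:polynomial}. This also applies to $q_1$ and to the $z_j$, which we add to the list.
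\end{proof}

We write $q_l$ also for $q_l(u,g)$ and for its residue in $L$. Write $f^\flat=\Phi_1(q)/\Phi_2(q)$, with polynomials $\Phi_1,\Phi_2$ over $\OO$. Lift $\Phi_2$ to the valuation ring of $\KK$. Let $q_0=t^{-j_0}\Phi_2(q)$, where the constant integer $j_0$ is chosen so that $q_0$ has order zero.

\subsection{A disc in the limit}

Let $(\mathfrak K,\val)$ be a complete field with value group $\rr$ and valuation ring $\mathfrak K^\circ$. Let $\mathcal S$ be the ring of series $\sum\varphi_j\zeta^j\in\mathfrak K[[\zeta]]$ with $\val\varphi_j$ bounded below. These are the bounded analytic functions on the open unit disc. We consider two kinds of valuations of $\Frac\mathcal S$. The \emph{point valuations} are the orders of vanishing at closed points of the disc. The \emph{Gauss valuations} are
\[
\nu_s\Big(\sum\varphi_j\zeta^j\Big)=\min_j\,(j+s\val\varphi_j),\qquad s>0.
\]

\begin{proposition}\label{prop:disc}
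There are such a field $\mathfrak K$ and an embedding $L\subset\Frac\mathcal S$ with the following properties.
\begin{enumerate}
\item We have $\OO\subset\mathfrak K^\circ[[\zeta]]$. In this ring, $t$ is a unit times a monic polynomial divisible by $\zeta$.
\item Each of $q_1,\dots,q_r$ lies in $\mathcal S$ and has coefficients of valuation at least $-1$. The constant term of $q_1$ has negative valuation.
\item If $\nu$ is a point or Gauss valuation, and $z'$ is a transcendence basis of $L$ over $\kappa((t))$, then
\[
\frac1I\,\nu\left(\varpi^\flat/(\dlog z')^{\otimes I}\right)\leq1-(1-a)\nu(t).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The first four steps take place on a member of the sequence.

\emph{Step 1: A minimal model.}
Normalize the subring of $H$ generated by $\OO_K$ and $\cc[X]$, and localize at the center of $w$, which is a closed point. Let $V$ be the spectrum of this ring. It has dimension $d+1$, and its generic fiber is a localization of $X\times_{\mathbb A^k}\Spec K$. The elements $t,u_1,\dots,u_d$ form a system of parameters. The completion of $\OO_V$ has rank at most $e$ over $\widehat{\OO}_K[[u]]$. Hence the ideal $(t^N,u)$ has multiplicity at most $eN$.

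For a prime divisor $D$ over $V$, put $h_D=\ord_D(t)$. We call $D$ vertical if $h_D>0$, and horizontal otherwise. Fix a rational klt boundary $\Delta$ on $X$, and define $A_\Delta$ from $(X,\Delta)$ as $A$ was defined from $(X,B)$. Put $\beta=1/(4I)$. Choose a rational $\epsilon\in(0,\beta]$ with $\epsilon A_\Delta(w)\leq\beta$, and set
\[
A^\sharp(D)=(1-\epsilon)A(D)+\epsilon A_\Delta(D)+\beta h_D.
\]
All three terms are nonnegative, and $A^\sharp(D)>0$. If $A^\sharp(D)\leq1$, then $A(D)\leq1$, because $IA(D)\in\zz$. Horizontal divisors on $V$ satisfy $A^\sharp\leq1$. Along a vertical divisor $D$ on $V$, the $u_l$ are units with independent residues over $\kappa_k$. Since $B$ and $\Delta$ are effective, both $A(D)$ and $A_\Delta(D)$ are at most $A_{dy\wedge\dlog t}(D)=\alpha h_D$. Thus
\begin{equation}\label{eq:defect}
A^\sharp(D)\leq(\alpha+1)h_D\quad\text{for every vertical divisor $D$ on $V$.}
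\end{equation}

Take a log resolution $W\to V$ on which $w=\ord_E$ for a prime divisor $E$, and on which $1,q_1,\dots,q_r$ generate a line bundle $\OO_W(M)$. We have $0\leq M\leq C_1N\dv(t)$, and $E$ is not a component of $M$. Let $\Gamma$ be the boundary with coefficient
\[
b=1-A^\sharp(E)\in[1/(2I),1)
\]
along $E$, coefficient $1$ along the other vertical divisors, and coefficient $\max\{0,1-A^\sharp(D)\}$ along a horizontal divisor $D$. Put $\theta=(\alpha+1)/N$, so that $\theta\to0$. Then
\[
K_W+\Gamma+\theta M\sim_\qq\sum_{D\neq E\text{ vertical}}A^\sharp(D)D+\sum_{D\text{ horizontal}}\max\{0,A^\sharp(D)-1\}D+\theta M.
\]
On the left, replace $M$ with a general member of its linear system. The resulting boundary becomes klt after subtracting a small multiple of $\dv(t)$. So Theorem~\ref{thm:mmp} applies over $V$.

We obtain a $\qq$-factorial dlt pair $(V',\Gamma')$ which contains $E$. Write the transform of the right hand side as $\theta P$. The divisor $P$ is effective and semiample, and does not contain $E$. On the generic fiber it is exceptional and nef, hence zero. Therefore
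\begin{equation}\label{eq:horizontal}
A(D)\leq1\quad\text{for every horizontal divisor $D$ on $V'$.}
\end{equation}
The coefficient $p_F$ of $P$ along a vertical divisor $F\neq E$ is at least $A^\sharp(F)/\theta$. Hence
\begin{equation}\label{eq:far}
0<h_F/p_F\leq\theta/\beta\quad\text{and}\quad0\leq A(F)/p_F\leq2\theta.
\end{equation}
The negativity lemma over $V'$ gives $P\geq M$ on a common resolution. By~\eqref{eq:defect} and the negativity lemma over $V$, we have $P\leq C_2N\dv(t)$, where $C_2=C_1+1$.

\emph{Step 2: The number $P^d\cdot E$ is bounded.}
For $l$ divisible, consider the ideal
\[
\mathfrak a=t^{lC_2N}H^0(V',lP)+(t^N,u)^{lC_2}\subset\OO_V.
\]
It has multiplicity at most $(lC_2)^{d+1}eN$, and $w(\mathfrak a)=lC_2N$. On a resolution dominating $V'$, write $\mathfrak a\OO=\OO(-Z)$. The nef divisor $lC_2N\dv(t)-Z$ exceeds $lP$ by an effective divisor which does not contain $E$. So $(-Z)^d\cdot E\geq l^dP^d\cdot E$. The multiplicity of $\mathfrak a$ equals $(-Z)^d\cdot Z$, which is at least $w(\mathfrak a)(-Z)^d\cdot E$. We conclude that $P^d\cdot E\leq C_2^de$.

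\emph{Step 3: A point of codimension two.}
For a prime divisor $Y$ on the normalization of $E$, put $\deg Y=P^{d-1}\cdot Y\geq0$, and let $p_Y$ be the coefficient of $Y$ in the restriction of $P$. Bars denote restrictions of functions to $E$. We have $\dv(q_l)\geq-P$ for $l\geq1$. By~\eqref{eq:far}, we also have $\dv(q_0)\geq-C_3P$. Principal divisors have degree zero, so Step 2 gives
\[
\sum_Y\left(p_Y+|\ord_Y\bar q_0|\right)\deg Y\leq C_4.
\]
On a suitable resolution of $E$, the polar divisor $\Pi$ of the nonconstant function $\bar q_1$ is base point free. The Cartier divisor $M$ is nef there, and it is big by~\eqref{eq:indep}. Hence $\Pi\cdot P^{d-1}\geq\Pi\cdot M^{d-1}\geq1$. In other words,
\[
\sum_Y\max\{0,-\ord_Y\bar q_1\}\deg Y\geq1.
\]
Comparing the two sums, we find $Y$ with $p_Y>0$ and
\begin{equation}\label{eq:markov}
p_Y\geq-\ord_Y\bar q_1\geq C_4^{-1}\left(p_Y+|\ord_Y\bar q_0|\right).
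\end{equation}
The image of $Y$ in $V'$ is a component of $E\cap F$, for a vertical divisor $F\neq E$. Put $p=p_F$.

\emph{Step 4: Expansions.}
Take the cover $\kappa'[[\xi,\zeta]]$ of Lemma~\ref{lem:germ} at this component. The only vertical divisors through it are $E$ and $F$. So $t=\xi^{h_F}\varepsilon$, where $\varepsilon$ is a reduced equation of $E$, and $\mu=\ord_\zeta\varepsilon(0,\zeta)\leq2I$. Choose local functions $\chi_1,\dots,\chi_{n-1}$ lifting a transcendence basis of the residue field over $\cc$. We take as coefficient field $\kappa'$ the algebraic closure of $\cc(\chi)$. Write
\[
\omega\wedge\dlog t=U\,(\dlog\xi\wedge d\zeta\wedge d\chi)^{\otimes I}.
\]
By~\eqref{eq:horizontal}, we have
\begin{equation}\label{eq:U}
U^{-1}\in\xi^{-IA(F)}\varepsilon^{I(1-a)}\kappa'[[\xi,\zeta]].
\end{equation}

After adjoining $\xi^{1/\mu!}$, the series $\varepsilon$ is a unit times $\prod_{l=1}^\mu(\zeta-\zeta_l(\xi))$. We may assume that the first branch lies over $Y$. Replace $\zeta$ with $\zeta-\zeta_1(\xi)$. This does not change $U$. Now the order in $\zeta$ induces $w$. The order in $\xi$ on the branch $\zeta=0$, divided by $p$, induces $\ord_Y/p_Y$.

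Let $\partial_0,\dots,\partial_n$ be the derivations $\partial/\partial\zeta$, $\xi\,\partial/\partial\xi$, and $\partial/\partial\chi_j$. Define a bracket by
\[
\{f_1,\dots,f_d\}=\langle df_1\wedge\dots\wedge df_d\wedge\omega_0,\ \partial_0\wedge\dots\wedge\partial_n\rangle.
\]
It is alternating, and it is an $\OO_K$-linear derivation in each argument. We have
\begin{equation}\label{eq:bracket}
U=\left(\varpi/(dz)^{\otimes I}\right)\{z\}^I.
\end{equation}

\emph{Step 5: The limit.}
Let $\mathfrak E$ be the ultraproduct of the fields $\kappa'((\xi^{1/\mu!}))$. For $\varphi\in\mathfrak E$, let $\val\varphi\in[-\infty,\infty]$ be the limit of $\ord_\xi(\varphi)/p$. Put
\[
\mathfrak K=\{\val>-\infty\}/\{\val=\infty\}.
\]
This field is complete by saturation. Its value group is $\rr$, since $p\to\infty$.

A function of finite order has an expansion in $\mathfrak E((\zeta))$, obtained by keeping the finite powers of $\zeta$. By Lemma~\ref{lem:generators}(1), this embeds $L$ in $\mathfrak E((\zeta))$. The expansion of $\varpi/(dz)^{\otimes I}$ is that of $f^\flat$. Let $\widetilde{\mathcal S}\subset\mathfrak E[[\zeta]]$ be the ring of series whose coefficients have valuation bounded below. It surjects onto $\mathcal S$, compatibly with the derivations $\partial_j$. It contains $\OO$ and $q_0,\dots,q_r$, because $\xi^{\lceil p\rceil}q_l$ for $l\geq1$ and $\xi^{\lceil C_3p\rceil}q_0$ are regular on the cover. So we obtain a homomorphism $\OO[q_1,\dots,q_r]\to\mathcal S$.

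By~\eqref{eq:far}, both $\xi^{h_F}$ and $\xi^{IA(F)}$ have valuation zero. This gives (1), and by~\eqref{eq:U} the image of $U^{-1}$ lies in $t^{I(1-a)}\mathfrak K^\circ[[\zeta]]$. Inequality~\eqref{eq:markov} gives the remaining part of (2), and shows that $q_0$ has nonzero image.

The elements $\tau_1,\dots,\tau_k$ are units, so $t\{z\}\in\widetilde{\mathcal S}$. By~\eqref{eq:bracket}, the identity
\[
U^{-1}\,\Phi_1(q)\,(t\{z\})^I=t^{I+j_0}q_0
\]
holds in $\widetilde{\mathcal S}$, hence in $\mathcal S$. Thus $\{z\}\neq0$ in $\Frac\mathcal S$. Since the bracket is $\OO$-linear, the images of $z_1,\dots,z_d$ are algebraically independent over $\kappa((t))$. So our homomorphism is injective, and it extends to $L$.

Finally, let $z'$ and $\nu$ be as in (3). The chain rule and~\eqref{eq:bracket} give
\[
\varpi^\flat/(\dlog z')^{\otimes I}=U\,\delta^{-I},\qquad\delta=\langle\dlog z'\wedge\omega_0,\ \partial_0\wedge\dots\wedge\partial_n\rangle.
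\]
We have $\nu(U)\leq-I(1-a)\nu(t)$, so it remains to see that $\nu(\delta)\geq-1$. The form $\dlog z'\wedge\omega_0$ is a wedge product of logarithmic differentials. If $\nu$ is a point valuation, the $\partial_j$ preserve its valuation ring, so $\delta$ has at most a simple pole. If $\nu$ is a Gauss valuation, then $\partial_0$ lowers it by at most one, and the other derivations do not lower it.
\end{proof}

\subsection{Moving the section}

We now run a minimal model program on the limit, and use the disc to locate a vertical valuation which contradicts Proposition~\ref{prop:limit}.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $\mathcal W$ be a regular projective model of $L$ over $\OO$ on which $1,q_1,\dots,q_r$ generate a line bundle $\OO_{\mathcal W}(M)$. The divisor $M$ is effective and big. We may assume that $M$, $\dv(t)$, and the divisor of $\varpi^\flat$ are supported on a simple normal crossing divisor $\sum D_j$. Put $h_j=\ord_{D_j}(t)$.

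The line bundle $\Omega^d_{\mathcal W/\OO}(\log\sum D_j)$ is locally generated by forms $\dlog z'$. Let $Ia_j$ be the order along $D_j$ of $\varpi^\flat$, as a section of the $I$-th power of this bundle. Put $\Delta=\sum(1-a_j)D_j$. Then $K_{\mathcal W}+\Delta\sim_\qq0$, and $A^\flat$ is the log discrepancy function of $(\mathcal W,\Delta)$.

Proposition~\ref{prop:limit}(1) gives $a_j\geq a$ if $h_j>0$. A horizontal $D_j$ meets some vertical $D_{j'}$. The monomial valuations along their intersection give $la_j+a_{j'}\geq a$ for all $l\geq1$. Hence all $a_j$ are nonnegative. Proposition~\ref{prop:disc}(3) now reads
\begin{equation}\label{eq:key}
\sum_ja_j\nu(D_j)\leq1-(1-a)\nu(t)
\end{equation}
for every point or Gauss valuation $\nu$.

Call $D_j$ \emph{tame} if it is not a component of $M$ and one of the following holds:
\[
h_j=0\text{ and }a_j\leq1,\qquad\text{or}\qquad h_j=1\text{ and }a_j=a.
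\]
If $\nu$ is a point valuation and $\nu(D_j)>0$, then $D_j$ is tame. Indeed, $\nu(M)=0$ because the $q_l$ are analytic on the disc. Moreover, \eqref{eq:key} gives $a_j\leq1-(1-a)h_j$, and $a<1$.

Fix a rational $\beta\in(0,1-a)$. Let $\Gamma$ have coefficient $1-a_j-\beta h_j$ along the tame $D_j$, and coefficient $1$ along the others. Then
\[
K_{\mathcal W}+\Gamma\sim_\qq G:=\sum_{D_j\text{ not tame}}(a_j+\beta h_j)D_j.
\]
Choose an ample $\qq$-divisor $\Theta\leq M$. Let $\theta>0$ be a small rational number. Apply Theorem~\ref{thm:mmp} to $\Gamma$ plus a general effective divisor $\qq$-linearly equivalent to $\theta\Theta$. We obtain a $\qq$-factorial dlt pair $(\mathcal W',\Gamma')$ with $G'+\theta\Theta'$ semiample. Here primes denote transforms.

We claim that the Gauss valuation $\nu_1$ satisfies
\begin{equation}\label{eq:small}
\nu_1(G')\leq\theta\,(1-\nu_1(\Theta)).
\end{equation}
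Let $\sigma\in L$ be a nonzero section of $l(G+\theta\Theta)$, hence of $l(G+\theta M)$. Every point valuation vanishes on $G$ and on $M$. So $\sigma$ has no poles on the open disc, and is a power series converging on it. Therefore $s\mapsto-\nu_s(\sigma)/l$ is convex on $(0,\infty)$, with nonpositive limit at $0$.

By Proposition~\ref{prop:disc}(1), the numbers $\nu_s(t)$ are bounded. By~\eqref{eq:key}, so are the numbers $\nu_s(G)$. By Proposition~\ref{prop:disc}(2), we have $\nu_s(M)\leq s$. Thus our convex function is at most a constant plus $\theta s$. Its slopes are then at most $\theta$, so $-\nu_1(\sigma)/l\leq\theta$. For divisible $l$, these sections generate $l(G'+\theta\Theta')$. Hence $\nu_1(G'+\theta\Theta')\leq\theta$. The negativity lemma gives $\nu_1(\Theta')\geq\nu_1(\Theta)$, and~\eqref{eq:small} follows.

Let $T_0$ be the sum of the tame vertical divisors. Let $\Pi_0$ be the part of the polar divisor of $q_1$ supported on the horizontal $D_j$ with $a_j=0$. No pole of $q_1$ is tame. So there is a constant $C$, independent of $\theta$, such that
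\[
\dv(t)\leq T_0+CG\quad\text{and}\quad-\dv(q_1)\leq\Pi_0+CG.
\]
These inequalities push forward to $\mathcal W'$. By Proposition~\ref{prop:disc}, both $\nu_1(t)$ and $-\nu_1(q_1)$ are positive. For small $\theta$, inequality~\eqref{eq:small} then gives $\nu_1(T_0')>0$ and $\nu_1(\Pi_0')>0$. So a component $E$ of $T_0'$ meets a component $F$ of $\Pi_0'$.

Apply Lemma~\ref{lem:germ} to $(\mathcal W',\Gamma')$ at a generic point of $E\cap F$. Apart from $F$, every $D_j'$ through this point is tame. Hence
\[
\Delta'\geq F+(1-a)\dv(t)
\]
near it. On the cover $\kappa'[[\xi,\zeta]]$, let $\mu\geq1$ be the order of $t(0,\zeta)$. Let $\nu$ be the monomial valuation with $\nu(\xi)=l$ and $\nu(\zeta)=1$, where $l$ is a large integer. It restricts to a vertical valuation of $L$ with
\[
\nu(t)=\mu\quad\text{and}\quad A^\flat(\nu)\leq1-(1-a)\mu.
\]
Proposition~\ref{prop:limit}(1) forces $\mu=1$ and $A^\flat(\nu)=a$.

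Write $q_1=\xi^{-j}(\varphi(\zeta)+O(\xi))$ in $\kappa'((\zeta))((\xi))$, with $j>0$ and $\varphi\neq0$. For large $l$, we have $\nu(q_1)=-jl+\ord\varphi<0$. The residue of $q_1t^{-\nu(q_1)}$ is a nonzero element of $\kappa'$ times the residue of $(\xi/\zeta^l)^{-j}$, so it is transcendental over $\kappa$. This contradicts Proposition~\ref{prop:limit}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mather}]
If $\mld_x(X,B)<1$, the theorem follows from Proposition~\ref{prop:main} and~\eqref{eq:mather}. Assume that $\mld_x(X,B)=1$. The case $n=1$ is clear, so let $n\geq2$.

By adding to $B$ multiples of general divisors through $x$, we get a log canonical pair with a log canonical place $F$ centered at $x$. Since $X$ is of klt type, \cite{BCHM10} gives a birational morphism $Y\to X$ of Fano type which extracts only $F$, with $-F$ relatively ample. The pair $(Y,B_Y+F)$ is log canonical, and $-(K_Y+B_Y+F)$ is relatively ample. Its coefficients lie in $\frac1I\zz$. By~\cite[Theorem 1.8]{Bir19}, it has a monotone complement over $x$ whose index depends only on $n$ and $I$.

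Pushing down, we get a log canonical pair $(X,B^+)$ of bounded index with $B^+\geq B$ and $a_F(X,B^+)=0$. So the $\qq$-Cartier divisor $B^+-B$ passes through $x$. Put
\[
B'=\frac{IB+B^+}{I+1}.
\]
Let $E$ be centered at $x$. If $a_E(X,B)=1$, then $a_E(X,B')<1$. Otherwise $a_E(X,B)\geq1+1/I$, and $a_E(X,B')\geq1$. Thus $\mld_x(X,B')<1$, and every divisor computing it also computes $\mld_x(X,B)$. We conclude by applying the first case to $(X,B')$.
\end{proof}

\section{Small minimal log discrepancies}

Here we derive the remaining statements of the introduction from Theorem~\ref{thm:mather}.

\begin{proof}[Proof of Corollary~\ref{cor:mn}]
Write $\Lambda=\{b_1,\dots,b_s\}$ and $B=\sum_{j=1}^sb_jB_j$, allowing $B_j=0$. Consider the smallest rational affine subspace containing $b=(b_1,\dots,b_s)$. By~\cite[Theorem 5.6]{HLS19}, the point $b$ has a neighborhood in this subspace, depending only on $n$ and $b$, on which the pair stays log canonical. Choose in this neighborhood a rational simplex with positive coordinates and with $b$ in its interior.

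We get $B=\sum_lc_lB^{(l)}$, where the pairs $(X,B^{(l)})$ are log canonical of a fixed index $I'$. The fixed weights $c_l$ are positive, have sum one, and are linearly independent over $\qq$. For every $E$, we have $a_E(X,B)=c\cdot\mathbf a$, where $\mathbf a=(a_E(X,B^{(l)}))_l$ has entries in $\frac1{I'}\zz_{\geq0}$.

Only finitely many such vectors satisfy $c\cdot\mathbf a\leq2$, and $c\cdot\mathbf a=1$ only for $\mathbf a=(1,\dots,1)$. So we can fix rational weights $c'$ near $c$, with sum one, such that
\[
c\cdot\mathbf a\leq1\ \Longrightarrow\ c'\cdot\mathbf a\leq1,
\]
and such that $c\cdot\mathbf a\leq1$ and $c\cdot\mathbf a<c\cdot\mathbf a'$ imply $c'\cdot\mathbf a<c'\cdot\mathbf a'$. The pair $(X,\sum c'_lB^{(l)})$ has bounded index and mld at most one. A divisor computing its mld also computes $\mld_x(X,B)$. Now apply Theorem~\ref{thm:mather}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:acc}]
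Suppose that $a_i=\mld_{x_i}(X_i,\sum_jb_{ij}B_{ij})$ is strictly increasing in $[0,1]$. We may assume that each $B_{ij}$ passes through $x_i$. Log canonicity gives $\sum_jb_{ij}\leq n$, so the number of terms is bounded. After passing to a subsequence, this number is constant, and each sequence $b_{ij}$ is nondecreasing with limit $b_j>0$.

By the ACC for log canonical thresholds~\cite{HMX14}, the pair $(X_i,\sum_jb_jB_{ij})$ is log canonical at $x_i$ for large $i$. Its mld $a_i'$ satisfies $a_i'\leq a_i\leq1$. By Corollary~\ref{cor:mn}, it is computed by a divisor $E_i$ with $a_{E_i}(X_i,0)$ bounded. The integers $\ord_{E_i}(B_{ij})$ are then bounded as well. So $a_i'$ takes finitely many values, and we may assume that it is a constant $a'$. We obtain
\[
a'\leq a_i\leq a'+\sum_j(b_j-b_{ij})\ord_{E_i}(B_{ij}).
\]
Thus $a_i$ converges to $a'$ from above, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
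Let $r$ be the Cartier index, and let $o$ be the denominator of $a$. In this proof, bounded means bounded in terms of $n$, $e$, and $o$. Let $Y\to X$ be the index one cover. It is a Gorenstein klt germ with an action of $\mu_r$. The group acts by a faithful character on a generator $\omega$ of the canonical sheaf. Log discrepancies of $(X,B)$ are computed by $A_\omega$.

\emph{Step 1: A bounded arc.}
Let $v$ be an extension to $\cc(Y)$ of a divisor computing the mld. Write $\omega=f\dlog z$, with $z_j\in\cc(X)$ and $A_{\dlog z}(v)=0$. Then $\cc(Y)=\cc(X)(f)$, $f^r\in\cc(X)$, and $v(f)=a$. So the inertia group of $v$ is $\mu_o$, and $v$ is integer valued on the function field of $X_1=Y/\mu_o$.

It follows that the log quotient $(X_1,B_1)$ has mld equal to $a$. It has index $o$ and multiplicity at most $o^ne$. By Theorem~\ref{thm:mather}, we may replace $v$ with a valuation which is integer valued on $\cc(X_1)$, has $A_\omega(v)=a$, and has bounded Mather log discrepancy on $X_1$, hence on $Y$.

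Let $w$ be the Gauss extension of $v$ with $w(t)=1$. Completing $\cc(X_1)(t)$ gives an embedding in $\Omega((t))$, with $\Omega$ algebraically closed. It extends to an embedding $\gamma\colon\cc(Y)\to\Omega((t^{1/o}))$ inducing $v$, which we regard as an arc on $Y$.

Write $\widehat{\OO}_Y=\cc[[x_1,\dots,x_{n+c}]]/\mathfrak i$, where the $x_l\in\OO_Y$ are eigenfunctions minimally generating the maximal ideal. Since $Y$ is Cohen--Macaulay, we have $c\leq e-1$. Apply Lemma~\ref{lem:projection} to $Y$ and $v$, with general $y$. If $c>0$, extend $y,g$ to a basis of the linear forms by $g_2,\dots,g_c$. We get elements
\[
F_1=Q(y,g),\qquad F_l=Q_T(y,g)g_l-S_l(y,g)\quad(2\leq l\leq c)
\]
of $\mathfrak i$, which define $Y$ wherever $Q_T\neq0$. Their Jacobian determinant with respect to $g,g_2,\dots,g_c$ is $Q_T^c$. After reordering the $x_l$, the minor $\Delta=\det(\partial F_j/\partial x_{n+l})$ therefore satisfies $v(\Delta)\leq cv(Q_T)$. If $c=0$, there are no equations and $\Delta=1$.

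Put $dx=dx_1\wedge\dots\wedge dx_n$. On $Y$, the forms $dx/\Delta$ and $dy/Q_T^c$ agree up to a nonzero constant. Hence the regular eigenfunction $J=dx/\omega$ satisfies $v(J)\leq A_{dy}(v)=\widehat a(v)$. So there is a bounded integer $C$ with
\[
v(Q_T),\ v(\Delta),\ v(J)\leq C.
\]

\emph{Step 2: Twisting the arc.}
Fix $D=2o(2C+3)$ and $\epsilon=1/(2o(D+n+1))$. Suppose that $r>\epsilon^{-(n+c+1)}$. By the pigeonhole principle, there is $h\neq1$ in $\mu_r$ such that
\[
h^*\omega=e^{2\pi i\delta_0}\omega,\qquad h^*x_l=e^{2\pi i\delta_l}x_l,\qquad|\delta_0|,|\delta_l|<\epsilon.
\]
Here the $\delta$'s lie in $\frac1r\zz$, and $\delta_0\neq0$ by faithfulness. Replacing $h$ with its inverse if necessary, we may assume that $\delta_0<0$.

Define an arc of the ambient space by $\gamma_1(x_l)=t^{\delta_l}\gamma(x_l)$. Its coordinates have order at least $1/(2o)$. Give $x_l$ the weight $\delta_l$. Monomials of degree less than $D$ have weight of absolute value less than $1/(2o)$. Monomials of degree at least $D$ have order at least $2C+3$ along $\gamma$ and $\gamma_1$.

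In an eigenfunction, the weights of the monomials are congruent modulo $\zz$. So all its monomials of degree less than $D$ have the same weight. Since $\mathfrak i$ is generated by eigenfunctions, it has order at least $2C+3$ along $\gamma_1$. Similarly,
\[
\ord\gamma_1(J)=v(J)+\delta_1+\dots+\delta_n-\delta_0.
\]
For an arbitrary series, group the monomials of degree less than $D$ by weight. Distinct weights are distinct modulo $\frac1o\zz$, so distinct groups do not cancel along $\gamma_1$. Hence $\Delta$ and $Q_T$ have order at most $C+1$ along $\gamma_1$.

By Hensel's lemma, the equations $F_j=0$ have a unique solution $\gamma'$ over $\Omega[[t^{1/r}]]$ which has the same first $n$ coordinates as $\gamma_1$ and agrees with $\gamma_1$ to order greater than $C+1$. Since $\gamma'(Q_T)\neq0$, it is an arc on $Y$.

The automorphism $t^{1/r}\mapsto e^{2\pi i/r}t^{1/r}$ acts on $\gamma$ as an element $h_0\in\mu_o$, and on $\gamma_1$ as $h_0h$. By uniqueness, it acts on $\gamma'$ as $h_0h$ as well. Thus $\gamma'$ sends invariant functions to $\Omega((t))$.

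\emph{Step 3: The new log discrepancy.}
The substitution $x_j\mapsto t^{\delta_j}x_j$ is an automorphism of $\cc(t^{1/r},x_1,\dots,x_n)$. So $\gamma'$ defines a divisorial valuation $w'$ of $\cc(Y)(t^{1/r})$, with
\[
A_{dx\wedge\dlog t}(w')=A_{dx\wedge\dlog t}(w)+\delta_1+\dots+\delta_n.
\]
Since $w'(J)=\ord\gamma_1(J)$, we obtain
\[
A_{\omega\wedge\dlog t}(w')=a+\delta_0<a.
\]
The restriction of $w'$ to $\cc(X)$ is integer valued and centered at $x$. By Lemma~\ref{lem:forms}(3), this contradicts $\mld_x(X,B)=a$. Therefore $r\leq\epsilon^{-(n+c+1)}$.
\end{proof}

\end{document}
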